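\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathsf P}

\title{A Lee--Yang theorem for $\beta$-ensembles with $\beta\le 2$:\\
the Laguerre ensemble, and bulk universality for the planar Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ points of the complex plane be distributed according to
$\prod_{j<k}|x_k-x_j|^\beta\prod_l dw(x_l)$, where $w$ is any positive measure with enough finite moments. We study the generating function $\langle\prod_l z(x_l)\rangle$. For $0<\beta\le2$ it is shown not to vanish when the step function $z$ takes its values in the upper half plane, and this range of $\beta$ is best possible. It follows that the points are negatively associated, and that the number of them in any set is a sum of independent Bernoulli variables. In particular, Gaudin's product formula for gap probabilities extends to the Laguerre and other $\beta$-ensembles with $\beta\le2$. The main application is to the two-dimensional one-component plasma. For every $0<\beta\le2$ we prove that its bulk scaling limit exists and does not depend on the confining potential. The limit is invariant under Euclidean motions, it is mixing, and its charge fluctuations in a disc are asymptotically Gaussian with variance proportional to the perimeter. The proof of the Lee--Yang property lowers $\beta$ from the determinantal value $2$ by filling the plane with small ideal conductors, each one a copy of the CUE.
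\end{abstract}

\tableofcontents

\section{Introduction and summary}

In \cite{FW02} Forrester and Witte studied the Laguerre ensemble, with eigenvalue probability density function proportional to
\begin{equation}\label{LbE}
\prod_{l=1}^N\lambda_l^ae^{-\beta\lambda_l/2}\prod_{j<k}|\lambda_k-\lambda_j|^\beta,\qquad \lambda_l>0,
\end{equation}
through averages of the form
\begin{equation}\label{Etilde}
\tilde E_N^{(\beta)}((0,s);a,\mu;\xi)=\Big\langle\prod_{l=1}^N\big(1-\xi\chi_{(0,s)}(\lambda_l)\big)|\lambda_l-s|^\mu\Big\rangle .
\end{equation}
When $\mu=0$, the expansion of (\ref{Etilde}) about $\xi=1$ gives the probabilities that $(0,s)$ holds a prescribed number of eigenvalues. For $\beta=2$ they identified this average, up to a choice of branch, with a $\tau$-function of Painlev\'e V. For $\xi=1$ they identified its hard edge limit with a $\tau$-function of Painlev\'e III. Some of their integral identities hold for all $\beta$, and Painlev\'e theory has since been applied to $\beta=6$ and other even values \cite{Ru16,GIKM,IP}. A recent account of the hard edge is \cite{FRS}.

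The $\beta=2$ theory rests on the fact that (\ref{Etilde}) is a determinant. This fact has other consequences, which hold for every weight. The zeros in $\xi$ are real, as in Gaudin's formula \cite{Ga61,FL14}. The eigenvalues are negatively correlated. The density can be estimated by comparing Christoffel functions, and this is one route to universality. The purpose of the present paper is to show that these consequences persist on the whole interval $0<\beta\le2$, where no determinantal formula is known. They are strong enough to give the existence and universality of the bulk limit of the two-dimensional Coulomb gas on that interval.

We first fix the setting. Write $\Delta(x)=\prod_{j<k}(x_k-x_j)$. For a positive measure $w$ on $\C$ put
\begin{equation}\label{ZN}
Z_N(w)=\frac1{N!}\int|\Delta(x)|^\beta\,dw(x_1)\cdots dw(x_N),\qquad Z_0(w)=1 .
\end{equation}
The pair $(N,w)$ is called \emph{admissible} if $\int(1+|x|)^{\beta(N-1)}dw<\infty$ and the support of $w$ has at least $N$ points. Then $0<Z_N(w)<\infty$, and the integrand defines a point process $P_{N,w}$, which we call a gas. The number of points in a set $B$ is denoted $\cN(B)$. When $w$ has a density we denote this by $w(x)$. Measures on the line or the circle give the $\beta$-ensembles of random matrix theory.

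Our basic result is Theorem \ref{tLY}. For $0<\beta\le2$, distinct points $x_1,\dots,x_M\in\C$ and $1\le N\le M$, it states that
\begin{equation}\label{LY}
\sum_{S\subset\{1,\dots,M\},\ |S|=N}|\Delta(x_S)|^\beta\prod_{i\in S}z_i\ \neq\ 0
\qquad\text{whenever all }\ {\rm Im}\,z_i>0 ,
\end{equation}
where $x_S=(x_i)_{i\in S}$. For each $\beta>2$ this statement is false, even for points on a line. In the terminology of \cite{BBL}, (\ref{LY}) says that the gas is strongly Rayleigh.

Applied to (\ref{Etilde}) with $0<\beta\le2$, it gives the product formula (Corollary \ref{cG})
\begin{equation}\label{gaudin}
\tilde E_N^{(\beta)}((0,s);a,\mu;\xi)=\tilde E_N^{(\beta)}((0,s);a,\mu;0)\prod_{j=1}^N(1-\xi p_j),\qquad 0\le p_j\le1 ,
\end{equation}
together with its analogues at the hard edge, at the soft edge and in the bulk. For any admissible weight, the numbers of points in disjoint sets are negatively associated (Proposition \ref{pNA}). The one- and two-point correlation functions obey
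\begin{equation}\label{neg}
\rho^{(2)}(x,y)\le\rho(x)\rho(y).
\end{equation}
Gases with different weights and different numbers of points can be compared in the sense of stochastic order (Proposition \ref{pC}).

Now take $dw=e^{-NV(x)}d^2x$, with $V$ continuous and
\begin{equation}\label{growth}
\liminf_{|x|\to\infty}V(x)/\log|x|>\beta .
\end{equation}
This is the two-dimensional one-component plasma at coupling $\beta$. Let $\sigma$ be its equilibrium measure, which is the probability measure minimising $\int V\,d\sigma-\frac\beta2\iint\log|x-y|\,d\sigma(x) d\sigma(y)$. Call $x_0$ a \emph{bulk point} if it is interior to the support of $\sigma$, if $V$ is $C^2$ near $x_0$, and if $A:=\frac14\nabla^2V(x_0)>0$. Theorem \ref{tU} states that for $0<\beta\le2$, at every bulk point,
\begin{equation}\label{univ}
\big\{\sqrt{AN}\,(x_l-x_0)\big\}_{l=1}^N\ \longrightarrow\ \PP_\beta\qquad(N\to\infty)
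\end{equation}
in total variation on bounded sets. The point process $\PP_\beta$ depends only on $\beta$. It is invariant under Euclidean motions and has density
\[
\rho_\beta=\frac2{\pi\beta}.
\]
Theorem \ref{tS} shows that it describes a screening fluid. Its correlations decay and its tail $\sigma$-field is trivial, so there is no crystallisation for $\beta\le2$. The number of points in the disc $D_R$ of radius $R$ about the origin obeys a central limit theorem, and for a constant $v_\beta>0$,
\begin{equation}\label{JLM}
{\rm Var}\,\cN(D_R)\sim v_\beta R,\qquad
-\log{\rm Pr}\Big(\pm\big(\cN(D_R)-\rho_\beta\pi R^2\big)\ge R^\alpha\Big)\sim\frac{R^{2\alpha-1}}{2v_\beta}\quad(\tfrac12<\alpha<1).
\end{equation}

Some cases of (\ref{LY}) are in the literature. The case $\beta=2$ is determinantal \cite{BBL}. The case $\beta=1$ with the $x_i$ real follows from Purbhoo's theorem on the totally nonnegative Grassmannian \cite{Pu18}. The case $N=2$ amounts to Schoenberg's theorem that $|x-y|^\beta$ is of negative type \cite{Sc38}. For general $\beta\le2$, the weaker property of strong log-concavity follows from \cite{ALOV}. It gives (\ref{neg}) only up to a factor of $2$. That $\beta=2$ separates monotone from oscillatory correlations in the plasma was predicted by Jancovici \cite{Ja81}.

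On the line, bulk universality is known for all $\beta$ \cite{BEY,BH}. In the plane, (\ref{univ}) is known for $\beta=2$, where $\PP_2$ is the Ginibre process \cite{AHM,Be18}. For other $\beta$ the known results include:
\begin{itemize}
\item a variational principle for averaged limit points \cite{LS17};
\item central limit theorems for smooth statistics \cite{LS18,BBNY};
\item the existence of limits along subsequences \cite{AS21,Th24};
\item the DLR equations and translation invariance for such limits \cite{Le24}.
\end{itemize}
To our knowledge the uniqueness and universality of the limit have been open for every $\beta\neq2$; see the surveys \cite{Lew,Se24}. The two laws in (\ref{JLM}) were predicted in \cite{MY80} and \cite{JLM}. The best bound on the variance that we know of for $\beta\ne2$ is that of Lebl\'e \cite{Le21}, which improves on $R^2$ by a power of $\log R$.

The proof of (\ref{LY}) is electrostatic. In a $\beta=2$ gas, hold a large number of additional points on each of many small circles. Fixing these numbers preserves (\ref{LY}). By the strong Szeg\H o theorem each circle then responds as a neutral ideal conductor. A fine array of conductors is a dielectric, which multiplies the interaction of the remaining points by a factor $\beta/2<1$. That a Coulomb fluid acts as a conductor is familiar in physics \cite{Ja95}, and the array that we use is the coated disc construction of Hashin and Shtrikman \cite{HS62}. The passage from comparison inequalities to universality follows the pattern set for $\beta=2$ by Lubinsky \cite{Lu09} and Berman \cite{Be18}.

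Section 2 recalls the theory of stable polynomials and proves (\ref{LY}). Section 3 applies it to finite ensembles. Section 4 treats the bulk scaling of the planar gas, and Section 5 contains some concluding remarks.

\section{Stable polynomials and the Lee--Yang theorem}

\subsection{Overview of the tools}

A polynomial with real coefficients is \emph{stable} if it is identically zero, or if it has no zero with all variables in the open upper half plane. Random variables are \emph{negatively associated} if ${\rm Cov}(F,G)\le0$ whenever $F$ and $G$ are bounded increasing functions of disjoint subsets of them. We use three standard facts; see \cite[\S2]{Wa11} for the first two and \cite[Theorem 4.9]{BBL} for the third.

\begin{itemize}
\item[(S1)] Stability is preserved by differentiation, by giving a variable a real value, by setting variables equal, by multiplying variables by positive constants, and by limits in bounded degree. In particular, the coefficient of $t^n$ in a stable polynomial $f(z,t)$ is stable in $z$.
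\item[(S2)] If the $A_i$ are positive semidefinite Hermitian matrices, then $\det(\sum_iz_iA_i)$ is stable.
\item[(S3)] Finitely many $\{0,1\}$-valued random variables with a stable joint generating polynomial are negatively associated.
\end{itemize}

For signed measures write
\[
\I(\nu,\nu')=-\iint\log|u-v|\,d\nu(u)\,d\nu'(v),\qquad \I(\nu)=\I(\nu,\nu),\qquad
\phi_\nu(x)=-\int\log|x-u|\,d\nu(u).
\]
If $\nu$ has total mass zero and a smooth density on finitely many disjoint circles, then $-\nabla^2\phi_\nu=2\pi\nu$ and
\begin{equation}\label{energy}
\I(\nu)=\frac1{2\pi}\|\nabla\phi_\nu\|^2 .
\end{equation}
Here $\|\cdot\|$ is the norm of $L^2(\C)$. We write $D(c,r)$ for an open disc and $\omega(c,r)$ for the uniform probability measure on its boundary. The potential of $\omega(c,r)$ is constant in the disc, and outside the disc it equals that of a unit charge at $c$.

For the rest of this section the points $x_1,\dots,x_M$ and the number $N$ are fixed. The letter $S$ denotes a subset of $\{1,\dots,M\}$ of size $N$, and we put $z^S=\prod_{i\in S}z_i$ and $\delta_S=\sum_{i\in S}\delta_{x_i}$.

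\subsection{The CUE as an ideal conductor}

Let $C_1,\dots,C_m$ be circles bounding disjoint closed discs, none of which contains any $x_i$. Let $\cV$ be the space of signed measures which have a smooth density on $\bigcup_kC_k$ and total mass zero on each $C_k$.

\begin{prop}\label{pcond}
The following polynomial is stable:
\begin{equation}\label{cond}
\sum_Sz^S\,|\Delta(x_S)|^2\exp\Big(-\inf_{\nu\in\cV}\big\{\I(\nu)+2\I(\delta_S,\nu)\big\}\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $c_k$ be the centre of $C_k$ and $\omega_k$ its uniform probability measure. For $n\ge1$ put $d=N+mn$ and
\[
w=\prod_k|x-c_k|^{-2n}\Big(\sum_iz_i\delta_{x_i}+\sum_kt_k\omega_k\Big).
\]
Andr\'eief's identity reads
\[
\det\Big[\int x^j\bar x^{j'}dw\Big]_{j,j'=0,\dots,d-1}=\frac1{d!}\int|\Delta|^2\,dw^{\otimes d}.
\]
The left side is stable in $(z,t)$ by (S2). By (S1), the coefficient of $(t_1\cdots t_m)^n$ is stable in $z$.

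On the right side, this coefficient comes from configurations with $N$ points among the $x_i$ and $n$ points $u_{k,1},\dots,u_{k,n}$ on each $C_k$. Put $\nu_k=\sum_l\delta_{u_{k,l}}-n\omega_k$ and $\nu=\sum_k\nu_k$. The factor $|x-c_k|^{-2n}$ is constant on $C_k$, and outside $C_k$ it cancels the interaction with $n\omega_k$. The coefficient is therefore a positive constant times
\begin{equation}\label{finite}
\sum_Sz^S|\Delta(x_S)|^2\,\langle e^{-H_S}\rangle_n,\qquad
H_S=2\sum_{k<k'}\I(\nu_k,\nu_{k'})+2\I(\delta_S,\nu).
\end{equation}
The average is over independent copies of the $n$-point CUE, one on each circle. It remains to let $n\to\infty$.

Let the vector $X=(X_\alpha)$ list the real and imaginary parts of $\sqrt{2/j}\int e^{ij\vartheta}d\nu_k$ for $j\ge1$ and $k\le m$, where $\vartheta$ is the angle on $C_k$. Then
\[
H_S=\tfrac12X\cdot TX+b_S\cdot X
\]
for a real symmetric matrix $T$ and a real vector $b_S$. Their entries decay exponentially in the indices $j$, because $\log|u-v|$ is real analytic for $u\ne v$.

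In the same coordinates, $\nu\in\cV$ has $\sum_k\I(\nu_k)=\frac12|X|^2$, and hence $\I(\nu)=\frac12X\cdot(1+T)X$. An eigenvector of $T$ with non-zero eigenvalue has exponentially decaying entries, so it corresponds to an element of $\cV$. By (\ref{energy}), every eigenvalue of the compact operator $T$ exceeds $-1$. Thus $T\ge-1+c$ for some $0<c<1$.

We use the strong Szeg\H o theorem in its monotone form \cite[Chapter 6]{Si05}. For a real trigonometric polynomial $f=\sum_{j\ne0}f_je^{ij\vartheta}$, the CUE average of $\prod_le^{f(\vartheta_l)}$ increases with $n$ to the limit $\exp\sum_{j\ge1}j|f_j|^2$. For a finitely supported real vector $g$ this says
\begin{equation}\label{szego}
\langle e^{g\cdot X}\rangle_n\le e^{|g|^2/2},\qquad \lim_{n\to\infty}\langle e^{g\cdot X}\rangle_n=e^{|g|^2/2}.
\end{equation}
So $\langle X_\alpha^2\rangle_n\le1$, and the $X_\alpha$ converge in distribution to independent standard Gaussians. The entries of $T$ and $b_S$ are summable, so $H_S$ converges in distribution to the same expression in these Gaussians.

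To obtain uniform integrability, fix $s>1$ with $s(1-c)<1$. Let $T^L$, $b^L_S$ and $H^L_S$ denote the truncations to the first $L$ coordinates. The negative part $T^L_-$ has norm at most $1-c$ and trace at most $\sum|T_{\alpha\alpha'}|$. With $G$ a standard Gaussian vector in $\mathbb R^L$, (\ref{szego}) gives
\[
\langle e^{-sH_S^L}\rangle_n\le\mathbb E_G\big\langle e^{((sT^L_-)^{1/2}G-sb^L_S)\cdot X}\big\rangle_n
\le\mathbb E_G\,e^{\frac12|(sT^L_-)^{1/2}G-sb^L_S|^2}.
\]
The last Gaussian integral is bounded independently of $L$. By Fatou's lemma, $\sup_n\langle e^{-sH_S}\rangle_n<\infty$. Consequently
\[
\lim_{n\to\infty}\langle e^{-H_S}\rangle_n=\det(1+T)^{-1/2}\exp\big(\tfrac12b_S\cdot(1+T)^{-1}b_S\big).
\]
The exponent is minus the infimum in (\ref{cond}), and the determinant does not depend on $S$. Now apply (S1) to (\ref{finite}).
\end{proof}

\subsection{A dielectric built from conductors}

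Take $\eta>0$ so small that the closed discs $\bar D(x_i,\eta)$ are disjoint and lie in $D(0,1/\eta)$. Put
\[
\Omega=D(0,1/\eta)\setminus\bigcup_i\bar D(x_i,\eta),\qquad
q_S=\sum_{i\in S}\omega(x_i,\eta)-N\omega(0,1/\eta).
\]
The measure $q_S$ has total mass zero, and
\begin{equation}\label{Iq}
\I(q_S)=-2\log|\Delta(x_S)|+N(N+1)\log(1/\eta).
\end{equation}

\begin{prop}\label{pdiel}
Let $0<\theta<1$. For each small $\eta$ there are finitely many circles $C_k$, bounding disjoint closed discs in $\Omega$, such that for all $S$
\[
\inf_{\nu\in\cV}\I(q_S+\nu)=\theta\,\I(q_S)+o(1)\qquad(\eta\to0).
\]
\end{prop}

\begin{proof}
Define $\tau\in(0,1)$ by $\theta=(1-\tau^2)/(1+\tau^2)$. Write $\phi=\phi_{q_S}$, which is harmonic in $\Omega$. In the discs $D(x_i,\eta)$ its gradient is $O(1)$, and for $|x|>1/\eta$ it is $O(|x|^{-2})$, uniformly in $\eta$. So the $L^2$ norm of $\nabla\phi$ outside $\Omega$ is $O(\eta)$.

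For fixed $\eta$, the function $\nabla\phi$ is bounded and uniformly continuous on $\Omega$. By Vitali's covering theorem there are finitely many small discs $U_k=D(c_k,R_k)$, with disjoint closures in $\Omega$, which fill most of $\Omega$. Let $e_k=\nabla\phi(c_k)$, which is the mean of $\nabla\phi$ over $U_k$, and put $e=\sum_ke_k\chi_{U_k}$. We can choose the discs so that, for all $S$ at once,
\begin{equation}\label{pack}
\|\nabla\phi-e\|=O(\eta),\qquad\|e\|\le\|\nabla\phi\| .
\end{equation}
Let $C_k$ be the circle with centre $c_k$ and radius $\tau R_k$. Within $U_k$ write $r=|x-c_k|$.

\emph{Lower bound.} In $U_k$ expand $\phi=\phi(c_k)+\sum_{j\ge1}{\rm Re}\,(\alpha_j(x-c_k)^j)$. Define a continuous function $\psi$ as follows. It equals $\phi$ outside the $U_k$, it equals $\phi(c_k)$ inside $C_k$, and for $\tau R_k\le r\le R_k$
\[
\psi=\phi(c_k)+\sum_{j\ge1}{\rm Re}\,\big(\alpha_j(x-c_k)^j\big)\,\frac{1-(\tau R_k/r)^{2j}}{1-\tau^{2j}} .
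\]
This multiplies the Dirichlet integral over $U_k$ of the $j$th mode by $(1+\tau^{2j})/(1-\tau^{2j})\le1/\theta$. The modes are orthogonal, so $\|\nabla\psi\|^2\le\|\nabla\phi\|^2/\theta$. Since $\psi$ is constant on each $C_k$ and equals $\phi$ on the support of $q_S$, every $\nu\in\cV$ satisfies
\[
\I(q_S)=\int\psi\,d(q_S+\nu)=\frac1{2\pi}\int\nabla\psi\cdot\nabla\phi_{q_S+\nu}\,d^2x
\le\big(\I(q_S)/\theta\big)^{1/2}\,\I(q_S+\nu)^{1/2}.
\]
Hence $\I(q_S+\nu)\ge\theta\,\I(q_S)$.

\emph{Upper bound.} Let $E$ be the vector field which is
\[
E=\frac1{1+\tau^2}\nabla\Big[\Big(1-\frac{\tau^2R_k^2}{r^2}\Big)\,e_k\cdot(x-c_k)\Big]\qquad\text{for }\tau R_k<r<R_k,
\]
and which vanishes outside these annuli. On $\partial U_k$ its normal component equals that of $e_k$. Green's formula gives $\int_{U_k}|E|^2=\theta|e_k|^2\pi R_k^2$, so $\|E\|^2=\theta\|e\|^2$.

The field $E-e$ has no divergence across $\partial U_k$. Its divergence is carried by the circles $C_k$, where it is a first harmonic in the angle. Thus $F=\nabla\phi+E-e$ satisfies $-\nabla\cdot F=2\pi(q_S+\nu)$ for some $\nu\in\cV$. The difference $F-\nabla\phi_{q_S+\nu}$ is free of divergence, and so is orthogonal to $\nabla\phi_{q_S+\nu}$. By (\ref{pack}),
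\[
\|\nabla\phi_{q_S+\nu}\|\le\|F\|\le\sqrt\theta\,\|\nabla\phi\|+O(\eta).
\]
By (\ref{Iq}) we have $\|\nabla\phi\|^2=O(\log(1/\eta))$. Squaring gives $\I(q_S+\nu)\le\theta\,\I(q_S)+o(1)$.
\end{proof}

\subsection{The Lee--Yang theorem}

\begin{theorem}\label{tLY}
For $0<\beta\le2$, distinct points $x_1,\dots,x_M\in\C$ and $1\le N\le M$, the polynomial $\sum_{|S|=N}|\Delta(x_S)|^\beta z^S$ is stable. For each $\beta>2$ there are four real points for which the polynomial with $N=2$ is not stable.
\end{theorem}

\begin{proof}
By (S1) it suffices to treat $\beta<2$. Use the circles of Proposition \ref{pdiel} with $\theta=\beta/2$. They lie in $\Omega$, so $\I(\delta_S,\nu)=\I(q_S,\nu)$ for $\nu\in\cV$. By (\ref{Iq}), the coefficient of $z^S$ in (\ref{cond}) is
\[
\eta^{-N(N+1)}\exp\Big(-\inf_{\nu\in\cV}\I(q_S+\nu)\Big)=\eta^{-(1-\theta)N(N+1)}\,|\Delta(x_S)|^\beta\,(1+o(1)).
\]
Remove the power of $\eta$, which does not depend on $S$, and let $\eta\to0$. The first statement follows from Proposition \ref{pcond} and (S1).

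For the second, place unit masses at $0$ and $\pm1$, and mass $L^{-\beta}$ at $L$. Take $N=2$ and let $L\to\infty$. The pair $\{-1,1\}$ has weight $2^\beta$, and the weights of the other five pairs tend to $1$. With $Z=5+2^\beta$, the probabilities that $0$ and $L$ are occupied each tend to $3/Z$, and the probability that both are occupied tends to $1/Z$. For $\beta>2$ we have $Z>9$. So for large $L$ these two events are positively correlated, which by (S3) rules out stability.
\end{proof}

\section{Application to finite $\beta$-ensembles}

From now on $0<\beta\le2$.

\subsection{Negative association and the product formula}

\begin{prop}\label{pNA}
Let $(N,w)$ be admissible and let $B_1,\dots,B_m$ be disjoint Borel sets. Under $P_{N,w}$, the polynomial $\langle\prod_kz_k^{\cN(B_k)}\rangle$ is stable and the counts $\cN(B_k)$ are negatively associated. Each count is distributed as a sum of $N$ independent Bernoulli variables. In particular
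\begin{equation}\label{expmom}
\langle e^{t\cN(B)}\rangle\le\exp\big((e^t-1)\langle\cN(B)\rangle\big).
\end{equation}
\end{prop}

\begin{proof}
We may assume that the $B_k$ partition $\C$, since a variable can be set equal to $1$ at the end. Suppose first that $w$ has finite support. The generating polynomial of the occupation numbers of the atoms is a multiple of that in Theorem \ref{tLY}, with rescaled variables. The first two claims then follow from (S1) and (S3).

If $w$ has compact support, approximate the restrictions $w|_{B_k}$ weakly by finitely supported measures with disjoint and uniformly bounded supports. Since $|\Delta|^\beta$ is continuous, the joint law of the counts converges, and both claims pass to the limit. A general $w$ is treated by restricting it to large discs.

A stable polynomial in one variable with non-negative coefficients has only real non-positive zeros. Hence $\langle z^{\cN(B)}\rangle=\prod_{j=1}^N(1-p_j+p_jz)$ with $p_j\in[0,1]$, and this implies (\ref{expmom}).
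\end{proof}

\begin{cor}\label{cG}
Formula (\ref{gaudin}) holds for $a,\mu>-1$ and $s>0$. Suppose further that, along some sequence of gases, the counts in $m$ disjoint sets converge jointly in distribution. Then the limiting counts are negatively associated, and each has a generating function
\begin{equation}\label{gaudin2}
\langle(1-\xi)^{\cN}\rangle=e^{-p_0\xi}\prod_{j\ge1}(1-\xi p_j),\qquad p_0\ge0,\quad 0\le p_j\le1\ \ (j\ge1),\quad\sum_jp_j<\infty .
\end{equation}
\end{cor}

\begin{proof}
For (\ref{gaudin}), take $dw=\lambda^ae^{-\beta\lambda/2}|\lambda-s|^\mu d\lambda$ on $(0,\infty)$ and $B=(0,s)$. Negative association passes to limits in distribution. The variance of a Bernoulli sum is at most its mean, so the means of a convergent sequence are bounded. Arrange the Bernoulli parameters in decreasing order, so that the $j$th is $O(1/j)$. Pass to a subsequence along which each parameter converges and their sum converges. This gives (\ref{gaudin2}), with $p_0$ the part of the sum lost in the limit.
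\end{proof}

The corollary applies to bounded intervals in the hard edge, soft edge and bulk limits of the classical $\beta$-ensembles \cite{RR09,RRV,VV09}.

\subsection{Comparison of weights}

Write $P\preceq_BP'$ if $\langle F\rangle_P\le\langle F\rangle_{P'}$ for every increasing function $F$ of the counts in finitely many disjoint subsets of $B$. Let $\|P-P'\|_B$ be the supremum of $|P(\cA)-P'(\cA)|$ over the events $\cA$ determined by the points in $B$. It suffices to take events which depend on finitely many counts. For such an event both functions $\cN(B)\pm\chi_{\cA}$ are increasing. Therefore
\begin{equation}\label{TV}
P\preceq_BP'\quad\Longrightarrow\quad\|P-P'\|_B\le\langle\cN(B)\rangle_{P'}-\langle\cN(B)\rangle_P .
\end{equation}

Define
\[
K_{N,w}(x)=\frac{Z_{N-1}(|\cdot-x|^\beta w)}{Z_N(w)},\qquad\text{so that}\qquad Z_N(w+t\delta_x)=Z_N(w)\big(1+tK_{N,w}(x)\big).
\]
For $\beta=2$ this is the diagonal of the Christoffel--Darboux kernel. If $w$ has a density, then the density of the gas is $\rho(x)=w(x)K_{N,w}(x)$.

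\begin{prop}\label{pC}
Let $(N,w)$ and $(N',w')$ be admissible. Let $p$ be a non-zero polynomial of degree at most $N'-N$, such that $w'$ has no atom at a zero of $p$ and
\[
|p|^\beta w'\le w .
\]
\begin{itemize}
\item[(i)] If the two measures in this inequality agree on $B$, then $P_{N,w}\preceq_BP_{N',w'}$.
\item[(ii)] If $w$ and $w'$ have no atoms, then $|p(x)|^\beta K_{N,w}(x)\le K_{N',w'}(x)$ for all $x$.
\end{itemize}
\end{prop}

\begin{proof}
Write $|p|^\beta w'=gw$, with $0\le g\le1$ and $g=1$ on $B$. The law $P_{N,gw}$ is obtained from $P_{N,w}$ by reweighting with $\prod_lg(x_l)$. If $g$ takes finitely many values, this product is a decreasing function of counts outside $B$. Negative association then gives $P_{N,w}\preceq_BP_{N,gw}$. A general $g$ is a uniform limit of such functions.

Next let $(n+1,\tilde w)$ be admissible, and suppose $\tilde w$ has no atom at $y$. Consider the gas $P_{n+1,\tilde w+\delta_y}$. Given that $y$ is occupied, the other points have law $P_{n,|\cdot-y|^\beta\tilde w}$. Given that $y$ is vacant, they have law $P_{n+1,\tilde w}$. By negative association,
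\[
P_{n,|\cdot-y|^\beta\tilde w}\preceq_\C P_{n+1,\tilde w}.
\]
Letting $y\to\infty$ and using dominated convergence gives $P_{n,\tilde w}\preceq_\C P_{n+1,\tilde w}$. Apply the first of these relations once for each zero of $p$, and the second $N'-N-\deg p$ times. This gives $P_{N,gw}\preceq_\C P_{N',w'}$ and proves (i).

For (ii) we may assume $p(x)\ne0$. Apply (i) with $B=\{x\}$ to the measures $w+|p(x)|^\beta\delta_x$ and $w'+\delta_x$. An atom of mass $t$ at $x$ is occupied with probability $tK/(1+tK)$, which is increasing in $tK$.
\end{proof}

When $w$ has a density,
\[
\rho^{(2)}(x,y)=\rho(x)\,w(y)|y-x|^\beta K_{N-1,|\cdot-x|^\beta w}(y).
\]
Part (ii) with $p=\cdot-x$ now gives (\ref{neg}) at every pair of points. We also record the elementary sum rule
\begin{equation}\label{sum}
\int\big(\rho(x)\rho(y)-\rho^{(2)}(x,y)\big)\,d^2y=\rho(x).
\end{equation}

\subsection{A uniform bound on the density}

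Bounds of the following kind were obtained by Thoma \cite{Th24}, who averages over the position of one point. We give a short argument in the same spirit.

\begin{prop}\label{pB}
If $w$ is area measure on the unit disc, then $K_{n,w}(0)\le\frac8\pi(1+2/\beta)^2$ for all $n$.
\end{prop}

\begin{proof}
Give the point with the $k$th smallest modulus the score $1/(k(k+1))$. The total score is at most $1$. Single out one point $y$, let $p$ be the monic polynomial whose zeros are the other $n-1$ points, and let $m(r)$ be the number of these zeros in $D_r$. The expected total score is
\[
\frac1{(n-1)!\,Z_n(w)}\int|\Delta|^\beta\Big(\int_{D_1}\frac{|p(y)|^\beta\,d^2y}{(m(|y|)+1)(m(|y|)+2)}\Big)dw^{\otimes(n-1)} .
\]
Replacing the inner integral by $|p(0)|^\beta$ would give $K_{n,w}(0)$. So it is enough to bound the inner integral below by $\frac\pi8(1+2/\beta)^{-2}|p(0)|^\beta$.

Put $J(r)=\beta\int_0^rm(s)\,ds/s$. By Jensen's formula and Jensen's inequality, the mean of $|p|^\beta$ on the circle $|y|=r$ is at least $|p(0)|^\beta e^{J(r)}$. Also $m\le J'/\beta$ for $r\le1$. The inner integral is thus at least $\pi|p(0)|^\beta\int_{1/2}^1e^J(2+J'/\beta)^{-2}dr$. By H\"older's inequality,
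\[
\frac12\le\Big(\int_{1/2}^1e^J(2+J'/\beta)^{-2}dr\Big)^{1/3}\Big(\int_{1/2}^1e^{-J/2}(2+J'/\beta)\,dr\Big)^{2/3}.
\]
Since $J\ge0$, the last integral is at most $1+2/\beta$. This gives the required bound.
\end{proof}

\section{Bulk scaling of the planar gas}

\subsection{The Gaussian weight on a disc}

Let $w'$ have compact support and no atoms. By Proposition \ref{pC}(ii), $K_{n,w'}$ increases with $n$. Denote its limit by $K_{\infty,w'}$. If $h$ is harmonic on $\C$, then $e^h=|f|^\beta$ for an entire function $f$ without zeros. Using Taylor polynomials of $f$, for any $\epsilon>0$ and any disc we can find a polynomial $p$ with
\begin{equation}\label{taylor}
e^{h-\epsilon}\le|p|^\beta\le e^h\quad\text{on the disc}.
\end{equation}
Proposition \ref{pC}(ii) therefore gives, for admissible $(N,w)$ without atoms,
\begin{equation}\label{gauge}
e^hw'\le w\quad\Longrightarrow\quad e^{h(x)}K_{N,w}(x)\le K_{\infty,w'}(x).
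\end{equation}

Let $g_R$ be the measure $e^{-|y|^2}d^2y$ on $D_R$, and put $k_R=K_{\infty,g_R}(0)$. The function $|x|^2-|x-y|^2$ is harmonic in $x$. Using (\ref{gauge}) to compare $g_R$ with translates of $g_{R\pm|y|}$, we obtain
\begin{equation}\label{sandwich}
k_{R+|y|}\le e^{-|y|^2}K_{\infty,g_R}(y)\le k_{R-|y|},\qquad|y|<R .
\end{equation}

\begin{prop}\label{pK}
For $R\ge1$ the numbers $k_R$ are finite and non-increasing, and their limit satisfies $k_\infty\le\rho_\beta$.
\end{prop}

\begin{proof}
Monotonicity is the case $h=0$ of (\ref{gauge}). The case $h=-1$ and Proposition \ref{pB} show that $k_1<\infty$.

Fix $r\ge1$ and $R=r+1$. Let $\rho_n$ be the density of $P_{n,g_R}$, and write $K_n=K_{n,g_R}$. These functions are radial. By (\ref{sandwich}) we have $\rho_n\le k_1$ for $|y|\le r$, and also $K_n(0)\ge K_1(0)\ge1/\pi$.

The ratio $K_n(x)/K_n(0)$ is the average of $\prod_l|x-x_l|^\beta/|x_l|^\beta$ in the gas $P_{n-1,|\cdot|^\beta g_R}$. This gas has density $\rho_n^{(2)}(0,\cdot)/\rho_n(0)=\rho_n-c_n$. By (\ref{neg}) and (\ref{sum}), $0\le c_n\le\rho_n$ and $\int c_n=1$. Apply Jensen's inequality and then average over $|x|=r$. This gives
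\[
\beta\int\log^+\frac r{|y|}\,\big(\rho_n(y)-c_n(y)\big)\,d^2y\le\log\frac{K_n(r)}{K_n(0)}\le r^2+\log(\pi k_1).
\]
The bounds on $c_n$ give $\int\log^+(r/|y|)\,c_n(y)\,d^2y\le\log r+\pi k_1/2$. Let $n\to\infty$. By (\ref{sandwich}), $\rho_n$ increases to a function which is at least $k_\infty$ on $D_r$. Hence
\[
\beta k_\infty\pi r^2/2\le r^2+\beta\log r+C,
\]
with $C$ independent of $r$. Now let $r\to\infty$.
\end{proof}

\subsection{A criterion for convergence}

\begin{prop}\label{pcrit}
Let $(N_j,w_j)$ be admissible pairs with densities, and let $\rho_j$ be the density of $P_j=P_{N_j,w_j}$. Suppose that
\begin{itemize}
\item[(a)] there are harmonic functions $h_j$ on $\C$ such that $\log w_j(y)-h_j(y)\to-|y|^2$ uniformly on bounded sets;
\item[(b)] $\liminf_j\rho_j(y)\ge\rho_\beta$ for every $y$.
\end{itemize}
Then $\rho_j\to\rho_\beta$ boundedly on bounded sets, and there is a point process $\PP_\beta$ such that $\|P_j-\PP_\beta\|_B\to0$ for every bounded $B$. This process is the same for all such sequences, and it is invariant under Euclidean motions.
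\end{prop}

\begin{proof}
Apply (\ref{gauge}) with $w'$ the translate of $g_R$ centred at $y$. By (a) this gives $\rho_j(y)\le(1+o(1))k_R$, uniformly for bounded $y$, for every $R$. Together with (b) and Proposition \ref{pK}, it proves the first claim and shows that $k_\infty=\rho_\beta$.

Let $B\subset D_L$ and $R>L+1$. By (a) and (\ref{taylor}) there are polynomials $p_j$ such that $w_j/(|p_j|^\beta e^{-|y|^2})\to1$ uniformly on $D_R$. Let $\tilde w_j$ equal $|p_j|^\beta e^{-|y|^2}$ on $D_R$ and $w_j$ elsewhere, and let $\tilde P_j=P_{N_j,\tilde w_j}$. Then $d\tilde P_j/dP_j$ is proportional to $e^{Y_j}$, where $|Y_j|\le\epsilon_j\cN(D_R)$ and $\epsilon_j\to0$. The means $\langle\cN(D_R)\rangle_{P_j}$ are bounded, so (\ref{expmom}) shows that $e^{Y_j}\to1$ in $L^2(P_j)$. Hence $\|\tilde P_j-P_j\|_B\to0$ and $\langle\cN(B)\rangle_{\tilde P_j}\to\rho_\beta|B|$.

By Proposition \ref{pC}(i), $\tilde P_j\preceq_BP_{n,g_R}$ for all $n\ge N_j+\deg p_j$. It follows from (\ref{TV}) and (\ref{sandwich}) that, uniformly in such $n$,
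\[
\|P_j-P_{n,g_R}\|_B\le(k_{R-L}-\rho_\beta)|B|+o(1)\qquad(j\to\infty).
\]
Given two indices $j$ and $j'$, use the same large $n$ for both. This gives
\[
\limsup_{j,j'\to\infty}\|P_j-P_{j'}\|_B\le2(k_{R-L}-\rho_\beta)|B|,
\]
and the right side tends to zero as $R\to\infty$.

So $P_j$ is a Cauchy sequence in total variation on each bounded set. The limits are consistent and define a point process. Any two sequences satisfying (a) and (b) can be interleaved, so they have the same limit. Finally, (a) and (b) are preserved by Euclidean motions, so the limit is invariant.
\end{proof}

By (\ref{expmom}) the counts in bounded sets have uniformly bounded exponential moments. The correlation functions therefore converge in $L^1_{\rm loc}$. Moreover (\ref{neg}), negative association and (\ref{gaudin2}) all hold for $\PP_\beta$.

\subsection{Universality}

\begin{theorem}\label{tU}
Let $0<\beta\le2$. Let $V$ be continuous on $\C$ and satisfy (\ref{growth}), and let $x_0$ be a bulk point, with $A=\frac14\nabla^2V(x_0)$. For the gas of $N$ points with weight $e^{-NV}$, the points $\sqrt{AN}(x_l-x_0)$ converge to $\PP_\beta$ in total variation on bounded sets. Their density converges to $\rho_\beta$ at every point.
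\end{theorem}

\begin{proof}
We may assume $x_0=0$ and $V\ge0$. Write $V=h+A|x|^2+o(|x|^2)$ near $0$, with $h$ a harmonic polynomial. In the variable $y=\sqrt{AN}x$ the weight satisfies (a) of Proposition \ref{pcrit}. To verify (b) we construct a peaking polynomial, and use it to compare the gas with a gas on the sphere.

\emph{A subharmonic minorant of $V$.} By \cite[Theorem I.1.3]{ST97} there is a constant $c$ such that $u=c+\beta\int\log|x-v|\,d\sigma(v)$ satisfies $u\le V$ outside a polar set, and $u\ge V$ on the support of $\sigma$, which is compact. Since $u$ is subharmonic and $V$ is continuous, $u\le V$ everywhere.

Choose $\delta>0$ so that $u=V$ and $V-h\ge A|x|^2/2$ on $D_{2\delta}$. Put $\eta=A\delta^2/4$, and choose $0<\epsilon<1/2$ with $2\epsilon\max_{|x|\le\delta}V<\eta$. Define
\[
\tilde u=\begin{cases}\max\{h,\ (1-2\epsilon)u-\eta\},&|x|\le\delta,\\ (1-2\epsilon)u-\eta,&|x|>\delta.\end{cases}
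\]
The second entry of the maximum is the larger one near $|x|=\delta$, and the first is the larger one near $0$. So $\tilde u$ is subharmonic, it equals $h$ near $0$, and
\begin{equation}\label{gap}
V-\tilde u\ge\min\{\eta,\ A|x|^2/2\}\quad\text{on }\C .
\end{equation}
By the Riesz representation, $\tilde u=\tilde c+\beta\int\log|x-v|\,d\tilde\sigma(v)$. Here $\tilde\sigma$ has mass $1-2\epsilon$, and its support is compact and does not contain $0$.

\emph{The peaking polynomial.} Choose monic polynomials $q_N$ of degree $\lfloor(1-2\epsilon)N\rfloor$, with zeros in the support of $\tilde\sigma$, whose zero counting measures divided by $N$ converge weakly to $\tilde\sigma$. Put $u_N=\tilde c+(\beta/N)\log|q_N|$. Near $0$ the harmonic functions $u_N$ converge uniformly to $h$, and so do their derivatives. We can therefore choose $b_N\to0$ and $c_N\to0$ so that
\[
v_N=u_N+c_N+\frac\beta N\lfloor\epsilon N\rfloor\log|1+b_Nx|
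\]
has the same value and gradient as $h$ at $0$. Note that $v_N=(\beta/N)\log|p_N|$ for a polynomial $p_N$ of degree at most $(1-\epsilon)N$.

We estimate $V-v_N$ in three regions.
\begin{itemize}
\item On a small disc about $0$ we have $|v_N-h|\le o(1)|x|^2$ as $N\to\infty$, uniformly in $x$.
\item If $x_N\to x$ then $\limsup u_N(x_N)\le\tilde u(x)$, because the logarithmic kernel is upper semicontinuous. By (\ref{gap}), on any compact set which avoids $0$ the function $V-v_N$ is bounded below by a positive constant for large $N$.
\item Everywhere $v_N\le C+\beta(1-\epsilon)\log(1+|x|)$, while $V\ge\beta\log|x|$ for large $|x|$.
\end{itemize}
Together these give $V-v_N\ge\kappa\log(1+|x|^2)$ on $\C$, for some $\kappa>0$ and all large $N$. Regard $W_N=|p_N|^\beta e^{-NV}$ as a function of $y$. We have shown that
\begin{equation}\label{peak}
W_N(y)\to e^{-|y|^2}\ \text{ uniformly on bounded sets},\qquad W_N(y)\le\Big(1+\frac{|y|^2}{AN}\Big)^{-\kappa N}.
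\end{equation}

\emph{Comparison with the sphere.} Fix $n$, and put $\gamma=2+\beta(n-1)/2$ and $s_n(y)=(1+|y|^2/\gamma)^{-\gamma}$. Under stereographic projection of $y/\sqrt\gamma$, the gas $P_{n,s_n}$ becomes $n$ points on the sphere, with density proportional to the product of the $\beta$th powers of their chordal distances. That law is invariant under rotations. Hence
\[
s_n(y)K_{n,s_n}(y)=\frac n{\pi\gamma}\Big(1+\frac{|y|^2}\gamma\Big)^{-2}.
\]

We have $e^{-|y|^2}\le s_n(y)$. The upper bound in (\ref{peak}) decreases with $N$, and for a fixed $N>\gamma/\kappa$ it lies below $s_n(y)$ when $|y|$ is large. So $W_N\le(1+\epsilon_N)s_n$ on all of $\C$, with $\epsilon_N\to0$. For large $N$ we have $\deg p_N\le N-n$. Proposition \ref{pC}(ii) then shows that the density in the variable $y$ satisfies
\[
\rho_N(y)\ge W_N(y)K_{n,s_n}(y)/(1+\epsilon_N).
\]
Therefore
\[
\liminf_{N\to\infty}\rho_N(y)\ge\frac n{\pi\gamma}\,e^{-|y|^2}\Big(1+\frac{|y|^2}\gamma\Big)^{\gamma-2}.
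\]
As $n\to\infty$ the right side tends to $2/(\pi\beta)$. This proves (b).
\end{proof}

\subsection{Screening and charge fluctuations}

\begin{theorem}\label{tS}
Let $0<\beta\le2$.
\begin{itemize}
\item[(i)] The two-point function of $\PP_\beta$ is $\rho_\beta^2-\rho_\beta c_\beta(x-y)$, where $c_\beta$ is a radial probability density with $\int|u|^2c_\beta(u)\,d^2u\le2$.
\item[(ii)] Let the event $\cA$ be determined by the points in a bounded set $B$, and $\cA'$ by the points at distance at least $d$ from $B$. Then
\[
|\PP_\beta(\cA\cap\cA')-\PP_\beta(\cA)\PP_\beta(\cA')|\le2\rho_\beta|B|/d^2 .
\]
In particular $\PP_\beta$ is mixing and has a trivial tail $\sigma$-field.
\item[(iii)] The asymptotic formulas (\ref{JLM}) hold with $v_\beta=2\rho_\beta\int|u|c_\beta(u)\,d^2u$. Furthermore $(\cN(D_R)-\rho_\beta\pi R^2)/\sqrt{v_\beta R}$ converges in distribution to a standard Gaussian.
\end{itemize}
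\end{theorem}

\begin{proof}
(i) That $c_\beta$ is non-negative and radial follows from (\ref{neg}) and Euclidean invariance. For the other claims take $V=|x|^2$. Then $\sigma$ is uniform on a disc of area $1/\rho_\beta$, and every interior point of this disc is a bulk point with $A=1$. In the variable $y=\sqrt Nx$ the weight is $e^{-|y|^2}$. Put
\[
\kappa_N(y,y')=\rho_N(y)\rho_N(y')-\rho_N^{(2)}(y,y')\ge0 .
\]
Since $\Delta$ is translation invariant, $\sum_ly_l$ is a centred complex Gaussian with $\langle|\sum_ly_l|^2\rangle=N$. By (\ref{sum}) this says
\[
\iint|y-y'|^2\kappa_N(y,y')\,d^2y\,d^2y'=2N .
\]
Let $Q$ be a unit square, and define
\[
m_{N,x}(u)=\int_Q\kappa_N(\sqrt Nx+y,\sqrt Nx+y+u)\,d^2y,\qquad\text{so that}\qquad\iint|u|^2m_{N,x}(u)\,d^2u\,d^2x=2 .
\]
By Fatou's lemma there is a bulk point $x$ with $\liminf_N\int|u|^2m_{N,x}(u)\,d^2u\le2\rho_\beta$. By Theorem \ref{tU}, $m_{N,x}\to\rho_\beta c_\beta$ in $L^1_{\rm loc}$. By (\ref{sum}), the total mass of $m_{N,x}$ tends to $\rho_\beta$. Along a subsequence the second moments are bounded, so no mass escapes to infinity. This proves (i).

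(ii) By approximation we may assume that both events depend on finitely many counts, and that $\cA'$ is determined by the points in a bounded set $B'$ at distance at least $d$ from $B$. The functions $\cN(B)\pm\chi_\cA$ and $\cN(B')\pm\chi_{\cA'}$ are increasing. By negative association, all four covariances between the first pair and the second pair are non-positive. Adding them two at a time gives
\[
|{\rm Cov}(\chi_\cA,\chi_{\cA'})|\le-{\rm Cov}(\cN(B),\cN(B'))=\rho_\beta\int_B\int_{B'}c_\beta(x-y)\,d^2y\,d^2x .
\]
Now use (i) and Chebyshev's inequality.

(iii) Since $c_\beta$ has mass one,
\[
{\rm Var}\,\cN(D_R)=\rho_\beta\int c_\beta(u)\,|D_R\setminus(D_R+u)|\,d^2u .
\]
The area in the integrand is at most $2R|u|$, and is asymptotic to $2R|u|$ as $R\to\infty$. Dominated convergence gives ${\rm Var}\,\cN(D_R)\sim v_\beta R$.

By (\ref{gaudin2}), $\cN(D_R)$ is distributed as a sum of independent Bernoulli variables and a Poisson variable. For each of these, the second derivative of the cumulant generating function at $t$ is within a factor $e^{|t|}$ of its value at $0$. Hence, uniformly in $R$ and $|t|\le1$,
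\[
\log\big\langle e^{t(\cN(D_R)-\rho_\beta\pi R^2)}\big\rangle=\tfrac12t^2\,{\rm Var}\,\cN(D_R)\,\big(1+O(|t|)\big).
\]
Taking $t$ of order $R^{-1/2}$ gives the central limit theorem. Taking $t$ of order $R^{\alpha-1}$ and applying the G\"artner--Ellis theorem gives the second formula in (\ref{JLM}).
\end{proof}

As a check, for $\beta=2$ one has $c_2(u)=\pi^{-1}e^{-|u|^2}$. Part (iii) then gives the known variance $R/\sqrt\pi$ of the Ginibre process.

\section{Concluding remarks}

Theorem \ref{tLY} also contains a Lee--Yang theorem for the two-component plasma. Let $X$ and $Y$ be disjoint finite subsets of $\C$, carrying the positive and negative charges respectively. The neutral grand partition function is
\[
\sum_{S\subset X,\ T\subset Y,\ |S|=|T|}z^S\zeta^T\,\frac{|\Delta(S)|^\beta\,|\Delta(T)|^\beta}{\prod_{x\in S,\,y\in T}|x-y|^\beta}.
\]
Up to factors depending on single sites, the summand is $|\Delta(S\cup(Y\setminus T))|^\beta$. So the sum is a monomial times the polynomial of Theorem \ref{tLY} for the set $X\cup Y$ and $N=|Y|$, evaluated at positive multiples of the $z_x$ and the $1/\zeta_y$. That polynomial is homogeneous, so the upper half plane may be replaced by the right half plane. For $0<\beta\le2$ the partition function thus has no zero when all fugacities have positive real part.

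Several questions are left open. Dielectrics can only weaken the interaction, and (\ref{LY}) fails for $\beta>2$, so our method says nothing about the plasma in that range. For $\beta<2$ we have bounded the second moment of $c_\beta$, whereas exponential decay is expected. The Stillinger--Lovett sum rule predicts that this second moment equals $1$. Finally, for $\beta=2$ the numbers $p_j$ in (\ref{gaudin}) are the eigenvalues of an integral operator, whose Fredholm determinant is the $\tau$-function of \cite{FW02}. For $\beta<2$ we have shown that such numbers exist, but we do not know a natural operator of which they are the eigenvalues.

\end{document}
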